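\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\pom}{\partial\Omega}
\newcommand{\db}{\overline{\partial}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[equation]{Definition}
\numberwithin{equation}{section}

\title{Uniform rectifiability implies the corona theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the corona theorem, with polynomial bounds, in every planar domain whose boundary is uniformly rectifiable. Equivalently, the boundary may be any homogeneous subset of any Ahlfors regular curve. This extends theorems of Carleson, for subsets of a line, and of Jones and NewDelman, for subsets of a Lipschitz graph. No connectivity condition is imposed, and harmonic measure need not be absolutely continuous. The main step is a weighted form of $\eps$-approximability in which the approximator is adapted to the dual function that it is tested against.
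\end{abstract}

\maketitle
\tableofcontents

\section*{List of symbols}

\begin{tabular}{cl}
$\Gamma$ & regular set containing $\pom$ (Definition \ref{def:ur})\\
$\Cc$, $M$ & Cauchy transform and maximal operator (Section \ref{s:not})\\
$V$, $\widehat L$ & cell, and hull of a domain $L$ (Section \ref{s:not})\\
$X(t)$, $\Sigma_t$ & cost of approximation and cut at precision $t$ (Section \ref{s:app})\\
$\|h\|_V$, $Y(V)$, $V^\flat$ & maximal norm on $V$ and two subsets of $V$ (Section \ref{s:max})\\
$W$ & truncated weight \eqref{e:W}\\
$K$, $D$, $w_K$, $a_D$ & regions, holes and their data (Proposition \ref{p:stop})
\end{tabular}

\section{Introduction}

The corona problem is a basic test of how the geometry of a boundary affects bounded analytic functions. It asks whether $F_1,\dots,F_n\in H^\infty(\Omega)$ generate the unit ideal as soon as $\sum|F_j|$ is bounded below. Carleson \cite{C1} proved that they do in the disc. Gamelin \cite{Gam} showed that the question for all planar domains amounts to finding bounds that do not depend on the connectivity.

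Let us recall the results closest to ours. A closed subset $E$ of a curve is \emph{homogeneous} if $\Hc^1(E\cap B(x,r))\gtrsim r$ for $x\in E$ and $r<\diam E$. Carleson \cite{C2} proved the corona theorem in $\C\setminus E$ for homogeneous $E\subset\mathbb R$, and Jones and Marshall \cite{JM} gave a general criterion in terms of Green's function. Garnett and Jones \cite{GJ} removed homogeneity on the line. Moore \cite{Mo} and Enr\'iquez-Salamanca and Gonz\'alez \cite{EG} did so on certain smooth curves. For rough curves, Jones (unpublished) and NewDelman \cite{N} treated homogeneous subsets of a Lipschitz graph.

The natural class containing these homogeneous examples is that of uniformly rectifiable (UR) sets, which in the plane are the homogeneous subsets of Ahlfors regular curves. Such a curve may cross itself and have infinitely many complementary components. Moreover, harmonic measure for the complement of a UR set can charge a set of length zero (see \cite{BJ} and the discussion in \cite{HT}). We show that the corona theorem nevertheless holds in the whole class.

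\begin{theorem}\label{t:corona}
Let $E\subset\C$ be UR with constant $C_0$, and let $\Omega$ be a union of components of $\C\setminus E$. There is $C=C(n,C_0)$ such that, if $F\colon\Omega\to\C^n$ is analytic, $0<\delta\le1/2$ and $\delta\le|F|\le1$, then there is an analytic $U\colon\Omega\to\C^n$ with
\[
\sum_{j=1}^nF_jU_j=1\qquad\text{and}\qquad|U|\le\delta^{-C}.
\]
\end{theorem}

Since homogeneity is assumed, Theorem \ref{t:corona} does not contain the results of \cite{GJ,Mo,EG}.

Our starting point is the work of Hofmann and Tapiola \cite{HT}. They observed that an $L^1$ gradient estimate can replace the harmonic measure estimates that fail without connectivity. Following Varopoulos \cite{V}, they split their data into a sparse piecewise constant part and a remainder, and treated the remainder by iterating the $\eps$-approximability theorem of \cite{HMM}. In the disc, $\eps$-approximability implies the corona theorem \cite[Chapter VIII]{Gar}, because Carleson measures act boundedly on $H^1$. That last step is unavailable to us. We bypass it by letting the approximator depend on the $H^1$ function. Admissible sets, defined in Section \ref{s:not}, are polygonal approximations of $\C\setminus E$.

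\begin{theorem}\label{t:approx}
Let $\Omega$ be admissible with constant $C_0$. Let $f$ and $G$ be analytic near $\overline\Omega$, with values in $\C^m$ and $\C^N$, and let $|f|\le1/2$ on $\overline\Omega$. For $0<t\le1/2$ there is $\varphi\in BV(\Omega;\C^m)$ such that
\[
|\varphi-f|\le t\qquad\text{and}\qquad\iint_\Omega|G|\,d|\nabla\varphi|\le t^{-C}\int_{\pom}|G|,
\]
where $C=C(m,N,C_0)$.
\end{theorem}

The proof keeps the outline of \cite{HT}. A stopping time argument, in the role of Garnett's decomposition lemma, produces a sparse piecewise constant function $w$. We then treat the set where $f$ is very close to $w$ as part of the boundary. This leaves simply connected domains, where a theorem of Bishop and Jones \cite{BJ} supplies the missing embedding. The errors are expressed through approximators of finer and coarser precision, and they are absorbed by a concavity argument. We also borrow Garnett's construction of approximators (Lemma \ref{l:disc}) and Lerner's device \cite{L} of stopping at a quantile (Section \ref{s:stop}).

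We expect that Theorem \ref{t:corona} holds whenever the analytic capacity of $E\cap B(x,r)$ is comparable to $r$ at all places and scales. We do not prove this.

Section \ref{s:not} contains definitions and quoted results. Sections \ref{s:app} and \ref{s:max} give estimates in simply connected domains. The sparse part is built in Section \ref{s:stop} and the remainder is decomposed in Section \ref{s:cells}. The two theorems are proved in Sections \ref{s:pf2} and \ref{s:pf1}.

\section{Notation and basic definitions}\label{s:not}

We use the following conventions.
\begin{itemize}
\item Single integrals over sets are taken with respect to length $\Hc^1$, and double integrals with respect to area, unless another measure is shown.
\item Implicit constants depend only on $C_0$, on the dimensions of the target spaces and, where it occurs, on an exponent $s$. They stay bounded when $s$ does.
\item $\Cc\sigma(z)=\frac1\pi\int\frac{d\sigma(\zeta)}{z-\zeta}$ and $Mh(x)=\sup_{r>0}r^{-2}\iint_{B(x,r)}|h|$.
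\end{itemize}

\begin{defin}[UR]\label{def:ur}
A closed, connected, unbounded set $\Gamma$ is \emph{regular} if $\Hc^1(\Gamma\cap B(x,r))\le C_0r$ for every disc. A closed set $E$ with more than one point is \emph{UR} if it lies in a regular set and $\Hc^1(E\cap B(x,r))\ge r/C_0$ for $x\in E$ and $r<\diam E$.
\end{defin}

This agrees with the usual definition in dimension one \cite{DS}. By connectedness, $\Hc^1(\Gamma\cap B(x,r))\ge r$ for $x\in\Gamma$.

\begin{defin}[Admissible sets]
An open set $\Omega$ is \emph{admissible} if it is the interior of a finite union of closed dyadic squares, $\pom$ lies in a regular set $\Gamma$, and $\Hc^1(\pom\cap B(x,r))\ge r/C_0$ for $x\in\pom$ and $r\le\diam\Omega$.
\end{defin}

\begin{lemma}\label{l:tools}
Let $\Gamma$ be regular.
\begin{enumerate}
\item[(a)] For every finite vector measure $\sigma$ on $\C$ we have $\Hc^1(\Gamma\cap\{M(\Cc\sigma)>\lambda\})\lesssim\|\sigma\|/\lambda$.
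\item[(b)] There is $\alpha=\alpha(C_0)\in(0,1)$ with the following property. Let $B$ be a disc of radius $r$ and let $h$ be analytic in $3B$, with $|h|\le a$. If $|h|\le b$ on a subset of $\Gamma\cap B$ of length at least $r/(2C_0)$, then $|h|\lesssim b^\alpha a^{1-\alpha}$ in $B$.
\item[(c)] If $\psi$ is a conformal map of the unit disc onto a domain $V$, then length on $\psi^{-1}(\Gamma\cap V)$ is a Carleson measure of norm $\lesssim1$.
\end{enumerate}
\end{lemma}

For (a), $M(\Cc\sigma)(x)$ is dominated by the maximal truncated Cauchy transform of $\sigma$ plus $\sup_r|\sigma|(B(x,r))/r$. Both map measures into weak $L^1(\Gamma)$, by David's theorem \cite{D} and \cite[Chapter 2]{T}. Part (b) is the two constants theorem, since the subset has one-dimensional content $\gtrsim r$. Part (c) is the theorem of Bishop and Jones \cite{BJ} that $\Hc^1(\psi^{-1}(\Gamma\cap V))\lesssim1$, applied to all Riemann maps of $V$.

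A \emph{cell} is a bounded simply connected domain $V$ with $\Hc^1(\partial V)<\infty$. Its Riemann map $\psi$ is continuous on the closed disc, $\psi'\in H^1$, and $\int(h\circ\psi)|\psi'|\,d\theta\le2\int_{\partial V}h$ for $h\ge0$ \cite[Chapter 10]{P}. If $\log h$ is subharmonic in $V$ and $h$ is continuous on $\overline V$, then
\begin{equation}\label{e:area}
\iint_Vh\lesssim\diam V\int_{\partial V}h.
\end{equation}
Indeed, majorize $h$ by the modulus of an outer function and use Cauchy's formula.

The \emph{hull} $\widehat L$ of a bounded domain $L$ is its union with the bounded components of its complement. It is simply connected and $\partial\widehat L\subset\partial L$.

By planarity, three disjoint cells have at most two common boundary points. Suppose that any two cells in a countable family are disjoint or have disjoint boundaries, as happens for hulls of disjoint domains. Then their boundaries overlap at most twice off a countable set. We use this without further comment when summing boundary integrals.

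\section{Weighted approximators and cuts}\label{s:app}

Until the end of Section \ref{s:pf2} we fix $\Omega,\Gamma,f,G$ as in Theorem \ref{t:approx}. After appending a small constant coordinate to $G$ and normalizing, we may assume that $|G|>0$ on $\overline\Omega$ and $\int_{\pom}|G|=1$. We set $G=0$ off $\overline\Omega$. Define the nonincreasing function
\[
X(t)=1+\frac1t\inf\Big\{\iint_\Omega|G|\,d|\nabla\varphi|:\varphi\in BV(\Omega),\ |\varphi-f|\le t\Big\}.
\]
Taking $\varphi=0$ and $\varphi=f$ gives
\begin{equation}\label{e:apriori}
X(1)=1,\qquad\sup_{0<t\le1}tX(t)<\infty.
\end{equation}
We have no uniform bound for the last supremum.

\begin{lemma}\label{l:cut}
For $0<t\le1$ there is a finite union of segments $\Sigma_t$, with $\pom\subset\Sigma_t\subset\overline\Omega$, such that $\int_{\Sigma_t}|G|\lesssim X(t)$ and $f$ oscillates by at most $C_1t$ on each component of $\Omega\setminus\Sigma_t$. Here $C_1=C_1(m)$.
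\end{lemma}

\begin{proof}
Take a nearly optimal $\varphi$ and average it over the squares of a very fine dyadic grid in $\Omega$. For adjacent squares of side $\ell$, Poincar\'e's inequality bounds $\ell$ times the difference of the averages by the variation of $\varphi$ on their union. Round the averages to a randomly translated lattice of mesh $t$. Let $\Sigma_t$ consist of $\pom$ and the edges across which the rounded value changes. Since $|G|$ is continuous and positive, the expectation of $\int_{\Sigma_t}|G|$ is $\lesssim X(t)$. The oscillation bound is clear.
\end{proof}

Next we refine \cite[Theorem VIII.6.1]{Gar}. The point is that the loss is only logarithmic where $|g|\approx t$.

\begin{lemma}\label{l:disc}
Let $V$ be a cell, $g\colon V\to\C^m$ analytic, $|g|\le1$ and $0<t\le1/2$. Put $\omega=(t/(t+|g|))^6$. There is $\varphi\in BV_{\rm loc}(V)$ with $|\varphi-g|\le t$ such that
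\[
\frac1t\iint_Vh\,\omega\,d|\nabla\varphi|\lesssim\log\frac1t\int_{\partial V}h
\]
whenever $\log h$ is subharmonic in $V$ and $h$ is continuous on $\overline V$.
\end{lemma}

\begin{proof}
By conformal mapping and Carleson's embedding theorem, it suffices to find $\varphi$ in the unit disc such that $t^{-1}\omega|\nabla\varphi|$ has Carleson norm $\lesssim\log(1/t)$. The function $v=\log(t^2+|g|^2)$ has oscillation $\lesssim\log(1/t)$ and satisfies $\Delta v\gtrsim t^{-2}\omega|g'|^2$. Hence $d\mu=(1-|z|)\Delta v\,dA$ has Carleson norm $\lesssim\log(1/t)$.

For a dyadic arc $I$ let $T_I$ be the top half of its Carleson box and $z_I$ its center. Let $T_I^*$ be a slight enlargement of $T_I$, and put $\omega_I=\sup_{T_I}\omega$. Fix a small constant $\kappa$. Call $I$ \emph{rough} if $(1-|z|)|g'(z)|>\kappa t$ somewhere in $T_I$. We claim that
\begin{equation}\label{e:rough}
\omega_I|I|\lesssim_\kappa\mu(T_I^*)\qquad\text{for rough }I.
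\end{equation}
Let $z_0$ minimize $|g|$ on $\overline{T_I}$, and put $q=|g-g(z_0)|$. Then $q\ge\beta:=c\kappa t$ at some point well inside $T_I^*$. By the maximum principle, $\{q\ge\beta\}$ contains a continuum joining that point to $\partial T_I^*$. If the component of $\{q<\beta/2\}$ containing $z_0$ also reaches $\partial T_I^*$, then $\min(q,\beta)$ has Dirichlet integral $\gtrsim\beta^2$ over $T_I^*$. If it does not, its image has area at least $\pi\beta^2/4$, counting multiplicity, by Lelong's inequality. In both cases $\iint_{T_I^*\cap\{q<\beta\}}|g'|^2\gtrsim\beta^2$. Since $\omega\approx\omega_I$ on this set, \eqref{e:rough} follows.

Put $\varphi=g$ on $T_I$ for rough $I$. The inequality $t^{-1}\omega|g'|\le\omega_I|I|^{-1}+|I|t^{-2}\omega|g'|^2$ shows that $T_I$ and its boundary contribute $\lesssim\mu(T_I^*)$. We also put $\varphi=g$ on the central disc, which similarly contributes $\lesssim\log(1/t)$.

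Divide the other arcs into trees. Starting from a maximal unassigned arc $I_0$, descend until reaching an arc $I$ that is rough or has $|g(z_I)-g(z_{I_0})|>t/2$. Such arcs are called stopping arcs and are left out of the tree. On the sawtooth $S$ formed by the sets $T_I$ of the tree, put $\varphi=g(z_{I_0})$. Then $|\varphi-g|\le t$ and $\omega\approx\omega_{I_0}$ on $S$.

Apply Green's formula to $|g-g(z_{I_0})|^2$ and $\log(1/|z|)$ on truncations of $S$. The top and the terms containing $g'$ on $\partial S$ contribute $O(\kappa t^2|I_0|)$, and the remaining terms on the bottom are nonnegative. Therefore the stopping arcs that are not rough have total length
\[
\lesssim\kappa|I_0|+t^{-2}\iint_S(1-|z|)|g'|^2.
\]
Let $E_S\subset I_0$ be the set not covered by stopping arcs. For small $\kappa$ we get
\[
\omega_{I_0}|I_0|\lesssim|E_S|+\mu(S)+\sum_{I\text{ rough stopping arc}}\omega_I|I|.
\]
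The sets $E_S$ are disjoint, the jumps of $\varphi$ are $O(t)$, and $\partial S$ has length $\lesssim|I_0|$. Now sum over the trees and rough arcs below a given arc $J$, using \eqref{e:rough}. Trees starting above $J$ contribute $O(|J|)$ to its box. This proves the Carleson estimate.
\end{proof}

\section{Maximal functions on cells}\label{s:max}

Let $V$ be a cell with Riemann map $\psi$. Write
\[
d(z)=d_V(z)=\dist(z,\partial V),\qquad\rho(z)=10^{-9}d(z),\qquad B_z=B(z,\rho(z)),
\]
and let $A_jh(z)$ be the average of $|h|$ over $jB_z$. With $N_*$ the non-tangential maximal operator of the disc, put
\[
[\Phi]_V=\int_0^{2\pi}N_*\big((\Phi\circ\psi)|\psi'|\big)\,d\theta,\qquad\|h\|_V=[A_1h]_V.
\]
These are finite for bounded functions. By Koebe's theorem and a change of aperture, replacing $\Phi\ge0$ by its supremum over hyperbolic discs of fixed radius changes $[\Phi]_V$ by a bounded factor. In particular, for $j\le10$ and a positive measure $\mu$,
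\begin{equation}\label{e:basic}
[A_jh]_V\lesssim\|h\|_V,\qquad\big[\rho^{-1}\mu(jB_z)\big]_V\lesssim\mu(V),\qquad\|h\|_V\lesssim\iint_V\frac{|h|}{d}.
\end{equation}
Let $\Gamma^*$ be the union of the discs $B(x,d(x)/2)$ over $x\in\Gamma\cap V$. Each such disc contains a part of $\Gamma$ of length at least $d(x)/2$, so Lemma \ref{l:tools}(c) gives
\begin{equation}\label{e:BJ}
\iint_{\Gamma^*}\frac{|h|}{d}\lesssim\|h\|_V.
\end{equation}

\begin{lemma}\label{l:dbar}
Suppose that $\db H$ is a finite measure in $V$ and $|H|\le h$, where $h$ is bounded and upper semicontinuous on $\overline V$. Then $\|H\|_V\lesssim\int_{\partial V}h+|\db H|(V)$.
\end{lemma}

\begin{proof}
Let $F=(H\circ\psi)\psi'$. The measure $\mu=\db F$ has the same total variation as $\db H$. Put
\[
F_1(z)=\frac1\pi\int\frac{1-|\zeta|^2}{(z-\zeta)(1-\overline\zeta z)}\,d\mu(\zeta).
\]
The average of the modulus of the kernel over a small hyperbolic disc about $z$ is $\lesssim(1-|\zeta|)/|1-\overline\zeta z|^2$. Thus the non-tangential maximal function of the averages of $|F_1|$ has $L^1$ norm $\lesssim\|\mu\|$. The function $F-F_1$ is analytic. Taking means over annuli that approach the circle shows that its $H^1$ norm is $\lesssim\int_{\partial V}h+\|\mu\|$. The maximal theorem for $H^1$ finishes the proof.
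\end{proof}

Fix $|w|\le1/2$, $s\ge6$ and $0<t_+\le1$. Set $g=f-w$, $\Sigma_+=\Sigma_{t_+}$ and
\begin{equation}\label{e:W}
W=\min(1,|g|/t_+)^s\quad\text{on }\overline\Omega.
\end{equation}
We also write
\[
Y=Y(V)=\{z\in V:\dist(z,\pom)\le10^{-4}d(z)\},\qquad V^\flat=\{z\in V:\dist(z,\pom)\ge\rho(z)\}.
\]
The truncation in \eqref{e:W} destroys subharmonicity. The next lemma shows that the cut $\Sigma_+$ compensates for this.

\begin{lemma}\label{l:trunc}
For $h=W|G|$ we have
\[
\|h\|_V\lesssim\int_{\partial V}h+\iint_Y\frac hd+\int_{\Sigma_+\cap V^\flat}|G|.
\]
\end{lemma}

\begin{proof}
Denote the right side by $\mathcal R$. Let $\mathcal U$ be the union of the components of $\Omega\setminus\Sigma_+$ on which $|g|\ge t_+$ everywhere. On the other components $|g|\le C_2t_+$, where $C_2=1+C_1$. Choose a cutoff $\chi$ that vanishes where $\dist(z,\pom)\le\rho$, equals $1$ where $\dist(z,\pom)\ge2\rho$, and has $|\nabla\chi|\lesssim1/d$. Lemma \ref{l:dbar} applied to $H=\chi G1_{\mathcal U}$ gives $\|H\|_V\lesssim\mathcal R$.

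Say that $z\in V$ has \emph{type 1} if the closure of $20B_z$ meets $\pom$. Say that it has \emph{type 2} if that closure lies in $\Omega$ and $|g|\ge2C_2t_+$ somewhere on the closure of $2B_z$. Let $\mathcal S$ be the set of these points, and let $\mathcal O=V\setminus\mathcal S$.

The function $h_0=(|g|/t_+)^s|G|$ is logarithmically subharmonic off $\pom$, and $h_0\approx h$ on $B_z$ for $z\in\overline{\mathcal O}\cap V$. Put
\[
v=\big((h_0\circ\psi)|\psi'|\big)^{1/2},\qquad n=N_*\big(((1_{\mathcal S}A_3h)\circ\psi)|\psi'|\big),
\]
and let $\mathcal P$ denote the Poisson integral. By the submean inequality, $v\le C\mathcal P[n^{1/2}]$ on $\psi^{-1}(\partial\mathcal O\cap V)$. Hence $(v-C\mathcal P[n^{1/2}])_+$, extended by zero off $\psi^{-1}(\mathcal O)$, is subharmonic. It is dominated by a multiple of $|\psi'|^{1/2}$, so it is $\lesssim\mathcal P[((h\circ\psi)|\psi'|)^{1/2}]$. The $L^2$ maximal theorem now bounds $[h1_{\mathcal O}]_V$. If $B_z$ contains a point $\zeta\in\mathcal S$, then $A_1h(z)\lesssim A_3h(\zeta)$. Altogether,
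\begin{equation}\label{e:sing}
\|h\|_V\lesssim\int_{\partial V}h+[1_{\mathcal S}A_3h]_V.
\end{equation}

For points of type 1 we have $3B_z\subset Y$, so by \eqref{e:basic} they contribute $\lesssim\mathcal R$. Let $z$ have type 2, and normalize $B_z$ to be the unit disc $B$. Choose $r\in(9,10)$ with $\int_{\partial(rB)}h\lesssim A_{10}h(z)$. By the maximum principle, a continuum $\gamma$ on which $|g|\ge2C_2t_+$ joins $\overline{2B}$ to $\partial(rB)$. Let $\varpi$ be the harmonic measure of $\partial(rB)$ in $rB\setminus\gamma$. Beurling's estimate gives $\varpi\le1-c$ on $3B$.

Let $L$ be a component of $rB\setminus\Sigma_+$. If $L\subset\mathcal U$, then $h=|H|$ on $L$. Otherwise $|g|\le C_2t_+$ on the closure of $\widehat L$, which therefore misses $\gamma$. We apply \eqref{e:area} on $\widehat L$ to $h_0e^{-\lambda\varpi}$, where $\lambda>0$. Summing over $L$ and restoring the scale, we obtain
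\[
A_3h(z)\lesssim e^{-c\lambda}A_{10}h(z)+\frac{e^\lambda}{\rho(z)}\int_{\Sigma_+\cap10B_z}|G|+A_3H(z).
\]
Here $10B_z\subset V^\flat$. Insert this in \eqref{e:sing}, use \eqref{e:basic}, and take $\lambda$ large enough to absorb the first term.
\end{proof}

\section{A sparse stopping time decomposition}\label{s:stop}

\begin{proposition}\label{p:stop}
There is $A_0=A_0(C_0)$ with the following property. For $0<\eta<1/2$ there is a countable family of bounded open sets $K$ with connected complement, called \emph{regions}. Each region has a vector $w_K$ with $|w_K|\le1/2$, and a family of disjoint discs $D\subset K$, called its \emph{holes}. A hole $D$ has center $x_D\in\pom$ and radius between $4r_D$ and $5r_D$. With
\[
a_D=\frac1{r_D}\iint_{B(x_D,100r_D)}|G|\qquad\text{and}\qquad K^\circ=K\setminus\bigcup D,
\]
the following hold.
\begin{enumerate}
\item[(a)] Let $B=B(x,r)$, with $x\in\pom$, $r\in2^{\mathbb Z}$ and $\overline{5B}\subset K$. If $B$ is \emph{bad}, meaning that
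\[
\iint_B|f-w_K||G|>\eta\iint_{100B}|G|,
\]
then $\overline{5B}$ meets $\overline D$ for a hole $D$ of $K$ with $r_D\ge r$.
\item[(b)] The sets $K^\circ$ are disjoint. Up to a null set, the rest of $\Omega$ is a disjoint union of cells $L\subset\Omega$.
\item[(c)] We have $\int_{\partial D}|G|\lesssim a_D$, $\sum_Dr_D<\infty$, and
\[
\sum_K\int_{\partial K}|G|+\sum_Da_D+\sum_L\int_{\partial L}|G|\lesssim\eta^{-A_0}.
\]
\item[(d)] The regions containing a given point form a chain, each lying in a hole of the previous one. Along this chain the numbers $r_D$ decrease geometrically.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\bH=(G,f\otimes G)$, extended by zero. Then $\nu=\db\bH$ is a vector measure on $\pom$ with $\|\nu\|\lesssim1$. We use a small parameter $\theta$, fixed at the end.

\emph{Step 1: the vector $w_K$.} Given $K$, choose a unit vector $e=e_K$ with $\nu(K)=|\nu(K)|e$. Let $P$ be the orthogonal projection onto $e^\perp$. Put $L_\zeta=\{(\gamma,\zeta\otimes\gamma):\gamma\in\C^N\}$, and let $w_K$ minimize $\dist(e,L_w)$ over $|w|\le1/2$.

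Writing $e=(e_0,e_1)$, we have $|e_1-\zeta\otimes e_0|\lesssim\dist(e,L_\zeta)$ for $|\zeta|\le1/2$. Considering separately $|e_0|\ge1/2$ and $|e_0|<1/2$, we find $|\zeta-w_K|\lesssim\dist(e,L_\zeta)$. Since $|Pv|\ge|v|\dist(e,L_\zeta)$ for $v\in L_\zeta$, it follows that
\begin{equation}\label{e:angle}
|f-w_K||G|\lesssim|P\bH|.
\end{equation}

\emph{Step 2: construction.} The first region is a disc of radius $2\diam\Omega$ centered in $\Omega$. Given a region $K$, go through the dyadic radii in decreasing order. At each radius select, for as long as possible, bad discs $B$ such that $\overline{5B}$ lies in $K$ and misses the closures of the holes already chosen. For each selected $B=B(x_D,r_D)$, choose by averaging a concentric hole $D$ with $\int_{\partial D}|G|\lesssim a_D$. This gives (a).

Fix a hole $D$ and write $r=r_D$ and $M_D=M(G1_D)$. Choose $\lambda=\lambda_D>0$ such that
\begin{equation}\label{e:quant}
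\Hc^1(\Gamma\cap\{M_D>\lambda\})\le\theta r\le\Hc^1(\Gamma\cap\{M_D\ge\lambda\}),
\end{equation}
and put $\mu_D=\theta\lambda r$. For $x\in\Gamma$ with $M_D(x)>5\lambda$, take the largest $\varrho$ with $\iint_{B(x,\varrho)\cap D}|G|\ge5\lambda\varrho^2$. Then $M_D>\lambda$ on $B(x,\varrho)$. By Vitali's lemma and averaging over radii, $\Gamma\cap\{M_D>5\lambda\}$ is covered by discs $B_i$ centered on $\Gamma$, with radii $r_1\ge r_2\ge\cdots$, such that
\[
\sum_ir_i\le10\theta r,\qquad\int_{\partial B_i\cap D}|G|+\frac1{r_i}\iint_{B_i\cap D}|G|\lesssim\lambda r_i.
\]
The next regions are the nonempty sets $K_i=(B_i\cap D)\setminus\bigcup_{j<i}\overline{B_j}$. Their complements are connected because the radii decrease. For $K'=K_i$ we write $x_{K'}$ and $r_{K'}$ for the center and radius of $B_i$, and set
\[
b(K')=\int_{\partial K'}|G|+\frac1{r_{K'}}\iint_{K'}|G|.
\]
Then
\begin{equation}\label{e:b}
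\sum_ib(K_i)\lesssim a_D+\mu_D.
\end{equation}

The cells in (b) are the components of $D\setminus(\Gamma\cup\bigcup\overline{B_i})$ that lie in $\Omega$. Since $|G|\lesssim M_D\le5\lambda$ on $\Gamma\cap D\setminus\bigcup B_i$, their boundaries carry a total of $\lesssim a_D+\mu_D/\theta$.

The holes of $K'$ are disjoint and centered on $\Gamma$, so their radii sum to $\lesssim r_{K'}$. For small $\theta$ this proves (b), (d) and $\sum r_D<\infty$. As $G$ is bounded, $\sum_D(a_D+\mu_D)$ is finite. It remains to estimate this sum.

\emph{Step 3: a martingale estimate.} Regions and holes form a tree under inclusion. For a member $S$ with children $S'$, put
\[
\xi(S)=|\nu|\Big(S\setminus\bigcup S'\Big)+\sum|\nu(S')|-|\nu(S)|\ge0.
\]
By telescoping, $\sum_S\xi(S)\le\|\nu\|$. Let $D$ be a hole of $K$. Let $K''$ range over the regions three steps below $D$ in the tree, so that $D\supset K'\supset D'\supset K''$. Define
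\begin{gather*}
\sigma_D=\nu|_{D\setminus\bigcup K''}+\sum\nu(K'')\delta_{x_{K''}},\qquad m_D=|\nu|\Big(D\setminus\bigcup K''\Big)+\sum|\nu(K'')|,\\
y_D=m_D-\re\langle\nu(D),e_K\rangle,\qquad b_D=\sum b(K'').
\end{gather*}
We have $m_D-|\nu(D)|=\xi(D)+\sum\xi(K')+\sum\xi(D')$. Also, the numbers $|\nu(D)|-\re\langle\nu(D),e_K\rangle$ sum to at most $\xi(K)$ over the holes of $K$. With \eqref{e:b}, this gives
\begin{equation}\label{e:sums}
\sum_Dy_D\lesssim1,\qquad\sum_Db_D\lesssim\sum_D(a_D+\mu_D).
\end{equation}
Stokes' theorem gives $|\nu(D)|\lesssim a_D$. Moreover $|Pv|^2\le2|v|(|v|-\re\langle v,e_K\rangle)$ for every vector $v$. By Cauchy--Schwarz,
\begin{equation}\label{e:sigma}
\|\sigma_D\|\le m_D\lesssim a_D+y_D,\qquad\|P\sigma_D\|\lesssim\big((a_D+y_D)y_D\big)^{1/2}.
\end{equation}

\emph{Step 4: representation in a hole.} The Cauchy--Pompeiu formula gives
\begin{equation}\label{e:rep}
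\bH1_D=O+\Cc\sigma_D+N,\qquad N=\sum_{K''}N_{K''},\qquad N_{K''}=\Cc\big(\nu|_{K''}-\nu(K'')\delta_{x_{K''}}\big).
\end{equation}
Here $O$ is the Cauchy transform of a measure on $\partial D$ of total variation $\lesssim a_D$.

By the same formula, $N_{K''}-\bH1_{K''}$ is the Cauchy transform of a measure of mean zero and variation $\lesssim b(K'')$, supported in $\overline{B}(x_{K''},r_{K''})$. Thus $|N_{K''}|$ has integral $\lesssim r_{K''}b(K'')$ over the doubled disc, and is $\lesssim r_{K''}b(K'')|z-x_{K''}|^{-2}$ outside it. Consequently
\[
MN_{K''}(x)\lesssim b(K'')\,r_{K''}^{1/2}|x-x_{K''}|^{-3/2}\qquad\text{if }|x-x_{K''}|\ge4r_{K''}.
\]
We have $\sum r_{K''}\lesssim\theta^2r$. Hence, for small $\theta$, the union $\mathcal E$ of the discs $B(x_{K''},\theta^{-1/2}r_{K''})$ satisfies
\begin{equation}\label{e:N}
\Hc^1(\Gamma\cap\mathcal E)\le\frac{\theta r}2,\qquad\int_{\Gamma\setminus\mathcal E}MN+\frac1r\iint_D|N|\lesssim\theta^{1/4}b_D.
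\end{equation}

\emph{Step 5: conclusion.} Combining \eqref{e:quant} and \eqref{e:sigma}--\eqref{e:N} with Lemma \ref{l:tools}(a), we get
\begin{equation}\label{e:mu}
\mu_D\lesssim a_D+y_D+\theta^{1/4}b_D.
\end{equation}
Next let $B=B(x_D,r)$ and $y=\|P\sigma_D\|+\theta^{1/4}b_D$. At each $x\in\pom\cap B$ the function $\bH$ vanishes on a small quadrant with vertex $x$. So \eqref{e:rep} gives
\[
|PO(x)|\lesssim M(\Cc P\sigma_D)(x)+MN(x).
\]
The set $\pom\cap B$ has length at least $r/C_0$. By Lemma \ref{l:tools}(a) and \eqref{e:N}, we have $|PO|\lesssim y/r$ on at least half of it. Also $|PO|\lesssim a_D/r$ on $3B$. Since $B$ is bad, \eqref{e:angle} and Lemma \ref{l:tools}(b) yield
\[
\eta a_D\lesssim\frac1r\iint_B|P\bH|\lesssim y^\alpha a_D^{1-\alpha}+y.
\]
Thus $a_D\lesssim\eta^{-1/\alpha}y$, and \eqref{e:sigma} gives
\[
a_D\lesssim\eta^{-2/\alpha}y_D+\eta^{-1/\alpha}\theta^{1/4}b_D.
\]
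Choose $\theta^{1/4}=c\eta^{1/\alpha}$ with $c$ small. Sum this inequality and \eqref{e:mu} over $D$, and use \eqref{e:sums} to absorb the terms $b_D$. We obtain $\sum(a_D+\mu_D)\lesssim\eta^{-2/\alpha}$. Hence (c) holds with $A_0=6/\alpha$.
\end{proof}

\section{Cells and Whitney squares}\label{s:cells}

Fix $s\ge6$ and $0<t_-<t_+\le1$. With a small constant $c$, set
\[
R=(t_+/t_-)^s,\qquad\eta=c\,t_-/R,
\]
and apply Proposition \ref{p:stop}. In a region $K$ we write $g=f-w_K$ and define $W$ by \eqref{e:W}.

\subsection{Construction}
Fix $K$. For each of its holes $D$, choose a concentric disc $D^+$ of radius between $20r_D$ and $25r_D$, and a radial segment joining $\partial D$ to $\partial D^+$. Let $O_D$ be the union of $\overline D$, the segment and $\partial D^+$. By averaging we can arrange that $\int_{\partial O_D}|G|\lesssim a_D$.

Let $Z_-$ be the closure of the union of the components of $\Omega\setminus\Sigma_{t_-}$ on which $\inf|g|\le t_-$. Then $|g|\le C_2t_-$ on $Z_-$ and $|g|\ge t_-$ on $\Omega\setminus Z_-$. Define
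\[
Z=(\C\setminus K)\cup(\C\setminus\Omega)\cup Z_-\cup\bigcup_DO_D.
\]
This set is closed, since the $O_D$ accumulate only on $\pom$.

The cells of generation zero are the components of the complement of the unbounded component of $Z$. They lie in $K$.

Suppose that a cell $V$ has been constructed. In a translated dyadic grid, consider the maximal squares $Q\subset V$ with $\diam Q\le10^{-6}\dist(Q,\partial V)$. Call $Q$ \emph{singular} if $3Q$ meets $\pom$, and \emph{marked} if $3Q$ meets $\Gamma$. Singular squares are marked. Averaging over translations and using \eqref{e:BJ}, we can choose the grid so that
\begin{equation}\label{e:grid}
\sum_{Q\text{ singular}}\int_{\partial Q}|g||G|\lesssim\iint_{Y(V)}\frac{|g||G|}{d_V},\qquad\sum_{Q\text{ marked}}\int_{\partial Q}W|G|\lesssim\|WG\|_V.
\end{equation}
For each singular $Q$, take the unbounded component of $Z\cup(\C\setminus\operatorname{int}Q)$. The components of its complement are \emph{children} of $V$.

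We record four properties of the construction.
\begin{enumerate}
\item[(i)] A child $V'\subset Q$ has $\diam V'\le10^{-6}\dist(Q,\partial V)$. Once $Q$ is smaller than the squares defining $\Omega$, its children lie in $\Omega$ and have no singular squares. So there are finitely many generations.
\item[(ii)] The boundary of a child lies in $\partial Z\cup(\partial Q\setminus Z)$, and that of a cell of generation zero lies in $\partial Z$. The perimeters of the marked squares of $V$ sum to $\lesssim\Hc^1(\Gamma\cap V)$. Hence $\sum_V\Hc^1(\partial V)<\infty$.
\item[(iii)] If $V$ meets $\overline D$, then $D^+\subset V$. Indeed, the connected set $O_D$ then misses the unbounded component used to define $V$, and that component cannot enter $D^+$ without crossing $\partial D^+$.
\item[(iv)] Summing over the cells of all regions, $\sum_V1_{V^\flat}\lesssim1$ on $\Omega$.
\end{enumerate}
To see (iv), let $z\in V^\flat$, so that $d_V(z)\lesssim\dist(z,\pom)$. If $z$ lies in a child of $V$, then $d_V(z)\approx\dist(z,\pom)$. By (i), this happens for boundedly many cells of each region. If $z$ lies in a hole $D$ of the region of $V$, then (iii) gives $r_D\approx\dist(z,\pom)$. By Proposition \ref{p:stop}(d), this happens for boundedly many regions.

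\subsection{The main estimate}

\begin{lemma}\label{l:main}
Summing over the cells of all regions, we have
\[
\sum_V\Big(\int_{\partial V}W|G|+\|WG\|_V+\int_{\Sigma_+\cap V^\flat}|G|\Big)\lesssim\frac{X(t_-)}R+X(t_+)+\frac{\eta^{-A_0}}{t_-}.
\]
\end{lemma}

\begin{proof}
Fix $K$ and put
\[
x_K=\int_{\Sigma_{t_-}\cap K^\circ}|G|,\qquad p_K=\int_{\partial K}|G|+\int_{\pom\cap K^\circ}|G|+\sum_{D\text{ hole of }K}a_D.
\]
Then $\sum_Kx_K\lesssim X(t_-)$ and $\sum_Kp_K\lesssim\eta^{-A_0}$. Summing over the cells of $K$, let
\[
\mathfrak B=\sum_V\int_{\partial V}|G|,\qquad\mathfrak G=\sum_V\|G\|_V,\qquad\mathfrak A=\sum_V\iint_{Y(V)}\frac{|g||G|}{d_V}.
\]
We claim that
\begin{equation}\label{e:three}
\mathfrak B\lesssim x_K+p_K+\mathfrak A/t_-,\qquad\mathfrak G\lesssim\mathfrak B+p_K,\qquad\mathfrak A\lesssim\eta\mathfrak G+p_K.
\end{equation}
The first inequality follows from (ii) and \eqref{e:grid}, because $|g|\ge t_-$ off $Z$.

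For the second, let $H_V$ be the restriction of $G$ to the part of $V$ outside its children and the holes. Put $m_V=\int_{\partial V}|G|+\|\db H_V\|$. The supporting sets are disjoint, so $\sum_Vm_V\lesssim\mathfrak B+p_K$. We write
\[
G1_V=H_V+\sum_{V'\text{ descendant of }V}H_{V'}+\sum_{D\subset V}G1_D.
\]
Lemma \ref{l:dbar} gives $\|H_V\|_V\lesssim m_V$. Since $H_{V'}=\Cc(\db H_{V'})$, we have $\iint|H_{V'}|\lesssim m_{V'}\diam V'$. If $V'$ is $k$ generations below $V$, then (i) and \eqref{e:basic} give $\|H_{V'}\|_V\lesssim2^{-k}m_{V'}$. Finally, $\|G1_D\|_V\lesssim a_Dr_D/d_V(x_D)$. By (i) and (iii), the sum of this over all $V\supset D$ is $\lesssim a_D$. The second inequality follows.

For the third, cover $Y(V)$ by discs $B=B(x,r)$ with $x\in\pom\cap V$, $r$ dyadic and $d_V(x)/400<r\le d_V(x)/200$. We can do this so that the discs $100B\subset\Gamma^*$ have bounded overlap. By \eqref{e:BJ}, the discs that are not bad contribute $\lesssim\eta\|G\|_V$.

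If $B$ is bad, then $\overline{5B}$ meets $\overline D$ for a hole with $r_D\ge r$. Then $B\subset B(x_D,11r_D)$, and $D^+\subset V$ by (iii). It follows that $d_V\approx r_D$ on $B(x_D,11r_D)$. For given $D$ this happens for boundedly many $V$, and each of them contributes $\lesssim a_D$. This proves \eqref{e:three}.

By (ii), $\mathfrak B$ is finite. For small $c$ we can therefore absorb terms in \eqref{e:three} and get
\[
\mathfrak B+\mathfrak G\lesssim x_K+p_K/t_-,\qquad\mathfrak A/t_-\lesssim x_K/R+p_K/t_-.
\]
Now $W\lesssim1/R$ on $Z_-$, and $W\le1/R+|g|/t_-$ everywhere. Using (ii), \eqref{e:grid} and \eqref{e:BJ} again,
\[
\sum_V\Big(\int_{\partial V}W|G|+\iint_{Y(V)}\frac{W|G|}{d_V}\Big)\lesssim\frac{\mathfrak B+\mathfrak G}R+p_K+\frac{\mathfrak A}{t_-}\lesssim\frac{x_K}R+\frac{p_K}{t_-}.
\]
Sum over $K$ and apply Lemma \ref{l:trunc}. By (iv), the integrals over $\Sigma_+\cap V^\flat$ sum to $\lesssim X(t_+)$.
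\end{proof}

\section{Proof of Theorem \ref{t:approx}}\label{s:pf2}

\begin{proposition}\label{p:rec}
There is $A=A(C_0)\ge1$, independent of $s$, with the following property. Let $s\ge6$, $t\le1/2$ and $0<3C_2t_-\le t\le t_+\le1$, and put $R=(t_+/t_-)^s$. Then
\begin{equation}\label{e:rec}
X(t)\lesssim\Big(\Big(\frac{t_+}t\Big)^s\log\frac1t+t^{-7}\Big)\Big(\frac{X(t_-)}R+X(t_+)+\Big(\frac R{t_-}\Big)^A\Big).
\end{equation}
\end{proposition}

\begin{proof}
Put $\tau=t/3$, and use the construction of Section \ref{s:cells}. From each cell $V$ remove the singular squares, the boundaries of the marked squares, and $\Sigma_+$. Call the remaining components that lie in $\Omega$ the \emph{pieces} of $V$. Let $J_V$ be the union of their boundaries. It lies in $\partial V$, $\Sigma_+\cap V^\flat$ and the boundaries of the marked squares. By Lemma \ref{l:main} and \eqref{e:grid},
\begin{equation}\label{e:J}
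\sum_V\int_{J_V}W|G|\lesssim\frac{X(t_-)}R+X(t_+)+\frac{\eta^{-A_0}}{t_-}.
\end{equation}

The pieces belonging to a region $K$ are disjoint. Since $|g|\le\tau$ on $Z_-$, they cover almost all of $\Omega\cap K^\circ\cap\{|g|>\tau\}$. A piece $L$ either lies in a square contained in $\Omega$ or misses $\Gamma$. As $\Gamma$ is connected, unbounded and contains $\pom$, in both cases $\widehat L$ is a cell contained in $\Omega$.

Let $\varphi_L$ be given by Lemma \ref{l:disc} for $g$ on $\widehat L$, at precision $\tau$. If $|g|\le C_2t_+$ on $L$, we apply that lemma with $h=(|g|/\tau)^s|G|$. Since $s\ge6$, we have $h\omega\gtrsim|G|$ where $|g|\ge\tau$. Otherwise $W=1$ on $\overline L$, and we apply it with $h=|G|$. In both cases
\begin{equation}\label{e:piece}
\frac1\tau\iint_{L\cap\{|g|\ge\tau\}}|G|\,d|\nabla\varphi_L|\lesssim\Big(\Big(\frac{t_+}t\Big)^s\log\frac1t+t^{-7}\Big)\int_{\partial\widehat L}W|G|.
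\end{equation}

Let $\Pi(\zeta)=(1-2\tau/|\zeta|)_+\zeta$. This map is $1$-Lipschitz, and $\Pi(\varphi_L)=0$ where $|g|\le\tau$. On $\Omega\cap K^\circ$ define
\[
\varphi=w_K+\sum_L\Pi(\varphi_L)1_L,
\]
summing over the pieces belonging to $K$. On each cell of Proposition \ref{p:stop}(b), let $\varphi$ be the approximator of $f$ from Lemma \ref{l:disc}. Then $|\varphi-f|\le t$ almost everywhere.

The estimates above, Proposition \ref{p:stop}(c) and the positivity of $|G|$ show that $\varphi\in BV(\Omega)$. Besides the variation inside the pieces and cells, $\nabla\varphi$ has jump parts. These lie on the sets $J_V\cap\{|g|\ge\tau\}$ and on the boundaries listed in Proposition \ref{p:stop}(c). Since $f$ is continuous, every jump has size at most $2t$. Also $1\lesssim(t_+/t)^sW$ where $|g|\ge\tau$.

The cells and boundaries of Proposition \ref{p:stop} thus contribute $\lesssim t^{-7}\eta^{-A_0}$ to $X(t)$. The remaining contributions are controlled by \eqref{e:J} and \eqref{e:piece}. This proves \eqref{e:rec} with $A=A_0+1$.
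\end{proof}

\begin{proof}[Proof of Theorem \ref{t:approx}]
Set $\eps=1/(10A)$, $s_0=100A$ and $\Phi(u)=s_0u+\sqrt u$. By \eqref{e:apriori},
\[
\mathfrak M=\sup_{u\ge0}X(e^{-u})e^{-\Phi(u)}<\infty.
\]

First let $t=e^{-u}$ with $u$ large. In \eqref{e:rec} take
\[
t_-=t^{1+\eps},\qquad t_+=t^{1-\eps},\qquad s=\Phi'(u)\in[s_0,s_0+1].
\]
Then $R=t^{-2\eps s}$, $\eps s\ge7$ and $\eps s+A(2\eps s+2)\le s_0/2$. Hence
\[
X(t)\lesssim u\big(t^{\eps s}X(t^{1+\eps})+t^{-\eps s}X(t^{1-\eps})+t^{-s_0/2}\big).
\]
The strict concavity of the square root gives
\[
\Phi((1\pm\eps)u)\le\Phi(u)\pm\eps su-c\eps^2\sqrt u.
\]
It follows that, for $u\ge u_0=u_0(m,N,C_0)$,
\[
X(e^{-u})e^{-\Phi(u)}\le Cu\big(\mathfrak Me^{-c\eps^2\sqrt u}+e^{-s_0u/2}\big)\le\tfrac12\mathfrak M+1.
\]

Now let $u\le u_0$. Apply \eqref{e:rec} with $t=e^{-u_0}$, $t_+=1$, $s=s_0+2$ and a small $t_-$. Since $X(1)=1$ and $X(t_-)\le\mathfrak Mt_-^{-s_0-1}$,
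\[
X(e^{-u})e^{-\Phi(u)}\le X(e^{-u_0})\le C(u_0)\big(t_-\mathfrak M+t_-^{-A(s_0+3)}\big).
\]
Fix $t_-$ so that $C(u_0)t_-\le1/2$. The two ranges together give $\mathfrak M\le\frac12\mathfrak M+C$. Hence
\begin{equation}\label{e:final}
X(t)\le t^{-C}\qquad\text{for }0<t\le1/2,
\end{equation}
which proves the theorem.
\end{proof}

\section{Duality and proof of Theorem \ref{t:corona}}\label{s:pf1}

We write $a\cdot b=\sum a_jb_j$, and $a\wedge b$ for the matrix $(a_jb_k-a_kb_j)$.

\begin{lemma}\label{l:adm}
Let $\Omega$ be admissible, and let $F$ be analytic near $\overline\Omega$ with $\delta\le|F|\le1$, where $\delta\le1/2$. Then $F\cdot U=1$ has an analytic solution in $\Omega$ with $|U|\le\delta^{-C}$.
\end{lemma}

\begin{proof}
Let $T$ be a $\C^n$-valued rational function with poles off $\overline\Omega$, and let $T^\perp(z)$ be its component orthogonal to $F(z)$. Then $G=T\wedge F$ is analytic and $|G|\approx|F||T^\perp|$. Apply \eqref{e:final} and Lemma \ref{l:cut} to $f=F/2$ and $G$, with $t=c\delta$. We obtain a cut $\Sigma$ such that $F$ oscillates by at most $\delta/2$ on each component $L$ of $\Omega\setminus\Sigma$, and
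\[
\int_\Sigma|T^\perp|\le\delta^{-C}\int_{\pom}|T^\perp|.
\]
On $L$ put $U^0=\overline{w_L}/(F\cdot\overline{w_L})$, where $w_L\in F(L)$. This function is analytic, $F\cdot U^0=1$ and $|U^0|\le2/\delta$. A jump $v$ of $U^0$ satisfies $v\cdot F=0$, so $v\cdot T=v\cdot T^\perp$. Cauchy's theorem in each $L$ therefore gives
\[
\Big|\int_{\pom}U^0\cdot T\,dz\Big|\le\Lambda\int_{\pom}|T^\perp|,\qquad\Lambda=\delta^{-C}.
\]
Choose $b$ on $\pom$ with $|b|\le\Lambda$, $b\cdot F=0$ and $b\cdot T\,dz=\Lambda|T^\perp|\,|dz|$. Then $U^0+b$ lies in the weak-star compact convex set
\[
\mathcal K=\{U\in L^\infty(\pom;\C^n):F\cdot U=1,\ |U|\le\Lambda+2/\delta\},
\]
and $\re\int_{\pom}(U^0+b)\cdot T\,dz\ge0$.

This holds for every $T$. By the Hahn--Banach theorem, some $U\in\mathcal K$ annihilates all $T$. Its Cauchy integral vanishes off $\overline\Omega$. By Plemelj's formulas, in $\Omega$ it is a function of Smirnov class with boundary values $U$. It is therefore the required bounded solution.
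\end{proof}

\begin{proof}[Proof of Theorem \ref{t:corona}]
Extending $F$ by $(1,0,\dots,0)$, we may assume that $\Omega=\C\setminus E$. Let $S$ be an open square with dyadic rational vertices that meets $E$. If $E$ is unbounded, $S$ may be arbitrarily large. If $E$ is bounded, we normalize so that $E\subset B(0,1)$ and $\diam E=1/2$, and take $S=(-4,4)^2$. Let $E_k$ be the union of the closed dyadic squares of side $2^{-k}$ that meet $E$, and put $\Omega_k=S\setminus E_k$. Then $\overline{\Omega_k}\subset\Omega$.

For large $k$ these sets are admissible, with a constant depending only on $C_0$. Indeed, add $\partial S$ and the edges of the squares of $E_k$ to the regular set containing $E$. A disc of radius $r$ meets $\lesssim1+2^kr$ of these squares, so the enlarged set is regular. For the lower bound, $\partial\Omega_k$ lies within distance $C2^{-k}$ of $(E\cap S)\cup\partial S$. The reverse inclusion holds as well, because $E$ is porous. The set $(E\cap S)\cup\partial S$ is Ahlfors regular up to the scale $\diam S$, and $\partial\Omega_k$ consists of edges of length $2^{-k}$. This gives the required lower bound.

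By Lemma \ref{l:adm} and normal families, there is a solution $U^1$ on $S\setminus E$ bounded by $\delta^{-C}$. If $E$ is unbounded, we let $S$ increase to $\C$ and are done.

If $E$ is bounded, Carleson's theorem \cite{C1} gives a solution $U^2$ on $\{|z|>2\}\cup\{\infty\}$ with a bound of the same form. Let $\chi$ be a smooth cutoff equal to $1$ on $\{|z|\le5/2\}$ and to $0$ on $\{|z|\ge3\}$. The matrix $\beta=\Cc\big((U^1\wedge U^2)\db\chi\,dA\big)$ is antisymmetric and bounded by $\delta^{-C}$. Since $(U^1\wedge U^2)F=U^1-U^2$, the function
\[
U=\chi U^1+(1-\chi)U^2-\beta F
\]
is analytic in $\Omega$. It satisfies $F\cdot U=1$ and $|U|\le\delta^{-C}$.
\end{proof}

\begin{thebibliography}{HMM16}

\bibitem[BJ90]{BJ} C. J. Bishop and P. W. Jones. Harmonic measure and arclength. \emph{Ann. of Math.} 132 (1990), 511--547.

\bibitem[Car62]{C1} L. Carleson. Interpolations by bounded analytic functions and the corona problem. \emph{Ann. of Math.} 76 (1962), 547--559.

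\bibitem[Car83]{C2} L. Carleson. On $H^\infty$ in multiply connected domains. In \emph{Conference on harmonic analysis in honor of Antoni Zygmund}, Wadsworth, 1983, 349--372.

\bibitem[Dav84]{D} G. David. Op\'erateurs int\'egraux singuliers sur certaines courbes du plan complexe. \emph{Ann. Sci. \'Ecole Norm. Sup.} 17 (1984), 157--189.

\bibitem[DS93]{DS} G. David and S. Semmes. \emph{Analysis of and on uniformly rectifiable sets}. Amer. Math. Soc., 1993.

\bibitem[EG18]{EG} J. M. Enr\'iquez-Salamanca and M. J. Gonz\'alez. On the corona theorem on smooth curves. arXiv:1811.04434.

\bibitem[Gam70]{Gam} T. W. Gamelin. Localization of the corona problem. \emph{Pacific J. Math.} 34 (1970), 73--81.

\bibitem[Gar81]{Gar} J. B. Garnett. \emph{Bounded analytic functions}. Academic Press, 1981.

\bibitem[GJ85]{GJ} J. B. Garnett and P. W. Jones. The corona theorem for Denjoy domains. \emph{Acta Math.} 155 (1985), 27--40.

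\bibitem[HMM16]{HMM} S. Hofmann, J. M. Martell and S. Mayboroda. Uniform rectifiability, Carleson measure estimates, and approximation of harmonic functions. \emph{Duke Math. J.} 165 (2016), 2331--2389.

\bibitem[HT20]{HT} S. Hofmann and O. Tapiola. Uniform rectifiability implies Varopoulos extensions. arXiv:2003.07749.

\bibitem[JM85]{JM} P. W. Jones and D. E. Marshall. Critical points of Green's function, harmonic measure, and the corona problem. \emph{Ark. Mat.} 23 (1985), 281--314.

\bibitem[Ler10]{L} A. K. Lerner. A pointwise estimate for the local sharp maximal function with applications to singular integrals. \emph{Bull. Lond. Math. Soc.} 42 (2010), 843--856.

\bibitem[Moo87]{Mo} C. N. Moore. The corona theorem for domains whose boundary lies in a smooth curve. \emph{Proc. Amer. Math. Soc.} 100 (1987), 266--270.

\bibitem[New10]{N} B. M. NewDelman. Homogeneous subsets of a Lipschitz graph and the corona theorem. arXiv:1002.3001.

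\bibitem[Pom75]{P} Ch. Pommerenke. \emph{Univalent functions}. Vandenhoeck \& Ruprecht, 1975.

\bibitem[Tol14]{T} X. Tolsa. \emph{Analytic capacity, the Cauchy transform, and non-homogeneous Calder\'on--Zygmund theory}. Birkh\"auser, 2014.

\bibitem[Var78]{V} N. Th. Varopoulos. A remark on functions of bounded mean oscillation and bounded harmonic functions. \emph{Pacific J. Math.} 74 (1978), 257--259.

\end{thebibliography}

\end{document}
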